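\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\A{{\mathbb A}}
\def\F{{\mathcal F}}
\def\N{{\mathcal N}}
\def\eps{\varepsilon}
\def\dimH{\dim_{\mathrm H}}
\def\dimB{\overline{\dim}_{\mathrm B}}

\numberwithin{equation}{section}

\begin{document}

\title[Contour lines of Gaussian random fields]
{Contour lines of Gaussian random fields and the Kondev--Henley conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the connected components of the level sets of rough Gaussian random fields. For a class of anisotropic, strongly locally nondeterministic fields, which includes the solutions of systems of stochastic heat equations, we show that the nontrivial components have strictly smaller dimension than the level set. Our main result concerns fractional Brownian motion indexed by the plane, with Hurst index $H$ close to $1$. Every nontrivial component of a given level set is almost surely a Jordan curve, and its Hausdorff and box dimensions are
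\[ 2-H-(2+o(1))\,\frac{1-H}{|\log(1-H)|} \qquad \text{as } H\to1. \]
This disproves the formula $(3-H)/2$ conjectured by Kondev and Henley in 1995.
\end{abstract}

\maketitle

\section{Introduction}

This paper studies the connected components of the level sets of rough Gaussian random fields. Local times measure a level set as a whole, and under strong local nondeterminism they do so very precisely. We ask how much of the level set is made of actual contour lines, and what the dimension of one such line is. Our examples are the fractional Brownian surface and the stochastic heat equation with additive noise.

Let $X=(X_1,\dots,X_d)$ be a continuous centered Gaussian field on $\R^N$ with i.i.d.~components. Fix $H_1,\dots,H_N\in(0,1)$, put $Q=\sum_j 1/H_j$, and let $\rho$ be a translation invariant metric comparable to $\sum_j|t_j-s_j|^{H_j}$. On a compact interval $T\subset\R^N\setminus\{0\}$ we use the following conditions.
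\begin{itemize}
\item[(A1)] $c\rho^2(t,s)\le \E[(X_1(t)-X_1(s))^2]\le C\rho^2(t,s)$ for $t,s\in T$.
\item[(A2)] $\mathrm{Var}(X_1(t)\,|\,X_1(t^1),\dots,X_1(t^n))\ge c\min_{0\le k\le n}\rho^2(t,t^k)$ for $n\ge1$ and $t,t^1,\dots,t^n\in T$, where $t^0=0$.
\item[(B)] There is $\delta\in(0,1)$ such that for $s,t,s',t'\in T$,
\[ \big|\E[(X_1(s)-X_1(t))(X_1(s')-X_1(t'))]\big|\le C\rho(s,t)^{1-\delta}\rho(s',t')^{1+\delta}. \]
\item[(C)] The constant functions belong to the Cameron--Martin space of $X_1|_T$.
\end{itemize}
Conditions (A1) and (A2) form condition (A) of Lee and Xiao \cite{LX}. Condition (B) says that increments of very different sizes are weakly correlated. Condition (C) serves only to pass from almost every level to every level.

The size of a whole level set is well understood. Under (A) with $d<Q$, its dimension in the metric $\rho$ is $Q-d$ whenever the local time is positive. Exact Hausdorff measure results were proved by Xiao \cite{X97}, by Baraka and Mountford \cite{BM}, and, for the stochastic heat equation, by Lee and Xiao \cite{LX}.

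Connected components have been studied rigorously for the Brownian sheet. Kendall \cite{Ke} showed that a typical point is disconnected from the rest of its level set. Mountford \cite{Mo} proved that the boundary of a bubble has smaller dimension than the level set, and Dalang and Mountford \cite{DM} computed that dimension. These proofs use the special structure of the sheet. Whether its level sets contain a Jordan curve is listed as open in \cite{DM}.

The best known case of the question is the \emph{fractional Brownian surface}, for which $N=2$, $d=1$, $X(0)=0$ and $\E[(X(t)-X(s))^2]$ is a constant multiple of $|t-s|^{2H}$. Mandelbrot \cite{Ma} proposed it as a model of the Earth's relief. Its level sets have dimension $2-H$, but this counts the coasts of all islands together. For a single contour line, Isichenko and Kalda \cite{IK} predicted the dimension $(10-3H)/7$. Kondev and Henley \cite{KH} then conjectured the value
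\begin{equation}\label{KH}
\frac{3-H}{2}.
\end{equation}
Formula \eqref{KH} agrees well with simulations and is the accepted value in the physics literature \cite{KHS,RV}. At $H=0$ it gives $3/2$, which is correct for the level lines of the Gaussian free field \cite{SS,Be}. Aizenman and Burchard \cite[Appendix A]{AB} asked for an extension of their theory of random curves to such contour lines. We know of no earlier rigorous estimate for $0<H<1$ beyond the trivial bounds $1$ and $2-H$.

We prove that \eqref{KH} is false. Write $\eps=1-H$ and $\ell=\log(1/\eps)$. Our main result, Theorem \ref{T:main}, states that for small $\eps$ and any given level, almost surely every component of the level set is a point or a Jordan curve, and every arc $\Gamma$ of these curves satisfies
\begin{equation}\label{main}
2-H-\frac{2\eps}{\ell}\Big(1+C\frac{\log\ell}{\ell}\Big)\le\dimH\Gamma\le\dimB\Gamma\le 2-H-\frac{2\eps}{\ell}\Big(1-\frac{C}{\sqrt\ell}\Big),
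\end{equation}
where $C$ is an absolute constant. The dimension is thus $1+(1-o(1))\eps$, whereas \eqref{KH} gives $1+\eps/2$. We also prove that for every $H\in(0,1)$ the dimension lies strictly between $1$ and $2-H$, and that the strict upper bound extends to all fields satisfying the conditions above.

The idea behind \eqref{main} is the following. Near a point $x$ and at scale $e^{-k}$, the suitably normalized surface is a plane of slope $g_k(x)$ plus an error of order one. As $k$ varies, $g_k(x)$ is a planar Ornstein--Uhlenbeck chain of typical size $\eps^{-1/2}$. A point can be cut off from a contour only at a scale where the slope is comparable to the error. The loss of dimension should therefore be the rate at which the chain hits a disc of bounded radius, and this rate is asymptotic to $2\eps/\ell$. The logarithm is the usual one for a small hole in two dimensions (compare \cite{Oz}). It makes the rate insensitive to the size of the disc, which is why our two bounds match.

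For the lower bound we do not follow a contour. We construct points at which the slope is large at every scale, and we call them gates. Each gate is the endpoint of a path above the level and of a path below it, and these paths force every nearby contour to pass through the gate. Points on the common boundary of a positive and a negative bubble were used for the Brownian sheet in \cite{Mo}. The measure that we put on the gates is built from a positive martingale, as in Kahane \cite{Ka}.

The paper is organized as follows. Section \ref{S:gen} proves the loss of dimension for anisotropic fields. Section \ref{S:all} treats the fractional Brownian surface with arbitrary $H$. Section \ref{S:up} introduces the slope process and proves the upper bound in \eqref{main}. Section \ref{S:gates} constructs the gates, and Section \ref{S:main} proves the main theorem. Section \ref{S:SHE} applies the results to stochastic heat equations.

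The letters $c$ and $C$ denote positive constants that may change from line to line. We write $B(x,r)$ and $B_\rho(x,r)$ for closed balls in the Euclidean metric and in $\rho$. Hausdorff and upper box dimension are denoted by $\dimH$ and $\dimB$, with a superscript $\rho$ when that metric is used. A \emph{continuum} is a compact connected set with more than one point. We use Dudley's entropy bound and Borell's inequality \cite{AT} without further reference.

\section{Connected components of level sets}\label{S:gen}

In this section $X$ satisfies (A) and (B) on $T$, and $T'$ is a compact interval in the interior of $T$. Given $\theta\in(0,1)$, let $r_k=\theta^k$. By (A1), almost surely, for all large $n$,
\begin{equation}\label{modulus}
|X(s)-X(t)|\le nr_n\quad\text{whenever } s,t\in T,\ \rho(s,t)\le r_n.
\end{equation}
The first lemma controls the oscillations on average over many scales. For $0<b\le1$, set
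\[ \omega(x,r,b)=\sup\{|X_1(s)-X_1(t)|: s,t\in B_\rho(x,r),\ \rho(s,t)\le 2br\}. \]

\begin{lemma}\label{L:osc}
For each $\theta$ there is $C$ such that, for $0<b\le1$, $1\le m\le n$ and $B_\rho(x,r_m)\subset T$,
\[ \P\Big\{\sum_{k=m}^n r_k^{-1}\omega(x,r_k,b)>Cb^{3/4}n\Big\}\le e^{-3n}. \]
Only \textup{(A1)} and \textup{(B)} are needed for this.
\end{lemma}

\begin{proof}
By Dudley's bound, the sum has mean at most $Cnb\sqrt{\log(e/b)}$. It is the supremum of centered Gaussian variables $\sum_k r_k^{-1}(X_1(s_k)-X_1(t_k))$ with $\rho(s_k,t_k)\le 2br_k$. By (B), the terms with indices $j$ and $k$ have covariance at most $Cb^2\theta^{\delta|j-k|}$. These variables therefore have variance at most $Cb^2n$, and Borell's inequality gives the result.
\end{proof}

\begin{lemma}\label{L:pred}
Let $(\F_j)_{j\in\Z}$ be a filtration. Let $w_j\in[0,5]$ be $\F_{j-1}$-measurable with $\sum_jw_j<\infty$, and let $\zeta_j\ge0$ be $\F_j$-measurable with $\E[e^{5\zeta_j}|\F_{j-1}]\le e^{5C}$. Then $\E\exp\sum_jw_j(\zeta_j-C)\le1$.
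\end{lemma}

\begin{proof}
Jensen's inequality gives $\E[e^{w_j(\zeta_j-C)}|\F_{j-1}]\le1$. Iterate over $|j|\le n$ and apply Fatou's lemma.
\end{proof}

Let $\Sigma_k(x)=\{s:\rho(s,x)=r_k\}$ and
\[ \N_{m,n}(x)=\Big\{\min_{s\in\Sigma_k(x)}|X_1(s)-X_1(x)|\le r_k\ \text{ for all } m\le k\le n\Big\}. \]
This event must occur if a large connected piece of a level set passes very close to $x$.

\begin{proposition}\label{P:arm}
There are $\theta\in(0,1)$ and $\alpha>0$ such that for each large $m$,
\begin{equation}\label{arm}
\sup_{x\in T'}\P(\N_{m,n}(x))\le C_m r_n^\alpha\quad\text{for all } n\ge m.
\end{equation}
\end{proposition}

\begin{proof}
Let $\F_k=\sigma(X_1(s):s\in T,\ \rho(s,x)\ge r_k)$, $M_k=\E[X_1(x)|\F_k]$ and $D_k=M_k-M_{k-1}$. By (A), the variance of $X_1(x)-M_k$ lies between $cr_k^2$ and $Cr_k^2$ for large $k$. We may thus fix $\theta\le1/2$ so small that the variance of $D_k/r_k$ is bounded above and below. The variable $D_k$ is Gaussian and independent of $\F_{k-1}$.

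Assume $n\ge2m$. Let $r_kO_k$ be the oscillation of $X_1$ on $\Sigma_k(x)$, which is $\F_k$-measurable. By Lemma \ref{L:osc} there is $K$ such that $S_0=\#\{k\in[m,n]:O_k\le K\}$ satisfies $\P\{S_0<n/4\}\le e^{-n}$. Choose points $s_k\in\Sigma_k(x)$. For a constant $K'$ to be fixed below, put
\[ I_k={\bf 1}\{O_k\le K,\ |M_{k+1}-X_1(s_k)|>(K+K'+1)r_k\},\qquad S=\sum_{k=m}^nI_k. \]
There is $p=p(K')>0$ with $\P(I_k=1|\F_k)\ge p{\bf 1}\{O_k\le K\}$. Hence $\E e^{pS_0/2-S}\le1$, and
\[ \P\{S\le pn/16\}\le e^{-n}+e^{-pn/16}. \]

On $\N_{m,n}(x)$, if $I_k=1$ then $|X_1(s_k)-X_1(x)|\le(K+1)r_k$, and so $\sum_{j\ge k+2}|D_j|>K'r_k$. On this event we therefore have
\[ \sum_jw_j\frac{|D_j|}{r_j}\ge K'S,\quad\text{where}\quad w_j=\sum_{m\le k\le n\wedge(j-2)}I_k\theta^{j-k}. \]
The weight $w_j\le1$ is $\F_{j-1}$-measurable, and $\sum_jw_j\le S$. Lemma \ref{L:pred} gives $\E[e^{(K'-C)S};\N_{m,n}(x)]\le1$, with $C$ independent of $K'$. Taking $K'=C+1$, we get $\P(\N_{m,n}(x)\cap\{S>pn/16\})\le e^{-pn/16}$. This proves \eqref{arm}.
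\end{proof}

Let $\mathcal K_\eta(z)$ be the set of points of $T'$ that lie in a connected subset of $X^{-1}(z)$ of $\rho$-diameter at least $\eta$. A negative upper bound on a dimension means that the set is empty.

\begin{lemma}\label{L:cover}
Suppose that \eqref{arm} holds for some $\theta$ and $\alpha$ and all large $m$. Then for Lebesgue almost every $z\in\R^d$, almost surely,
\begin{equation}\label{drop}
\dimB^{\,\rho}\,\mathcal K_\eta(z)\le Q-d-\alpha\quad\text{for all }\eta>0.
\end{equation}
Under \textup{(C)} this holds for every $z$.
\end{lemma}

\begin{proof}
Fix a large $m$ with $4r_m<\eta$, and let $n'=n-\lceil\sqrt n\rceil$. Let $\Lambda_n$ be an $r_n$-net of $T'$ with at most $Cr_n^{-Q}$ points. Suppose that $x\in\Lambda_n$ is within distance $r_n$ of $\mathcal K_\eta(z)$. Then $X^{-1}(z)$ meets $\Sigma_k(x)$ for $m\le k\le n$. For large $n$, \eqref{modulus} gives $|X(x)-z|\le nr_n\le r_{n'}$, so $\N_{m,n'}(x)$ occurs. Thus $\mathcal K_\eta(z)$ is covered by
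\[ V_n(z)=\#\{x\in\Lambda_n: \N_{m,n'}(x)\text{ occurs and }|X(x)-z|\le nr_n\} \]
balls of radius $r_n$. By \eqref{arm}, $\int\E V_n(z)\,dz\le r_n^{-(Q-d-\alpha)+o(1)}$. So for almost every $z$, almost surely, $\sum_nr_n^\gamma V_n(z)<\infty$ for all $\gamma>Q-d-\alpha$. This implies \eqref{drop}.

The convergence of these series is a property of $(X-z)|_T$. Under (C), the laws of these fields for different $z$ are equivalent, which proves the last assertion.
\end{proof}

\begin{theorem}\label{T:gen}
Suppose that $X$ satisfies \textup{(A)} and \textup{(B)} on $T$ and that $d<Q$. There is $\alpha>0$ such that for almost every $z$, and for every $z$ under \textup{(C)}, the bound \eqref{drop} holds almost surely. In particular, if $L(z,\cdot)$ is the local time, then $L(z,\cdot)$-almost every point of $T'$ is a connected component of $X^{-1}(z)$ by itself.
\end{theorem}

\begin{proof}
Combine Proposition \ref{P:arm} and Lemma \ref{L:cover}. By \cite[Theorem 3.2]{LX}, almost surely $L(z,B_\rho(t,r))\le Cr^{Q-d}(\log(1/r))^{d/Q}$ for all $t\in T'$ and all small $r$. Hence $L(z,\mathcal K_\eta(z))=0$ for every $\eta$.
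\end{proof}

We end the section with a criterion for (B).

\begin{lemma}\label{L:B}
Suppose that $\E[X_1(t)X_1(s)]=\int e_t\overline{e_s}\,d\mu$. Suppose that for some $H\in(0,1)$ and some nonnegative function $\|\cdot\|$ on the underlying space,
\[ |e_t(\zeta)-e_s(\zeta)|\le C\min\{1,\rho(t,s)^{1/H}\|\zeta\|\},\qquad \mu\{\|\zeta\|>u\}=Cu^{-2H}\quad(u>0). \]
Then \textup{(B)} holds.
\end{lemma}

\begin{proof}
Choose $\delta\in(0,1)$ with $H(1+\delta)\le1$. Put $r=\rho(s,t)^{1/H}$ and $r'=\rho(s',t')^{1/H}$. The left side of (B) is at most
\[ C\int_0^\infty\min\{1,ru\}\,(r'u)^{H(1+\delta)}u^{-2H-1}\,du=Cr^{H(1-\delta)}(r')^{H(1+\delta)}.\qedhere \]
\end{proof}

\section{Contours of the fractional Brownian surface}\label{S:all}

In Sections \ref{S:all}--\ref{S:main}, $X$ is the fractional Brownian surface of index $H$ and $\rho(t,s)=|t-s|^H$. A \emph{contour} is a component of a level set that has more than one point. Euclidean dimensions are $H$ times the dimensions in $\rho$, and $Q=2/H$.

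Condition (A) holds on the whole plane by Pitt \cite{P78}. The field has spectral density $b_H|\xi|^{-2-2H}$ for some $b_H>0$, so (B) follows from Lemma \ref{L:B} with $e_t(\xi)=e^{i t\cdot\xi}-1$. By Fourier inversion, every $\chi\in C_c^\infty(\R^2)$ with $\chi(0)=0$ lies in the Cameron--Martin space, and
\begin{equation}\label{CM}
\|\chi\|_{\mathrm{CM}}^2\le Cb_H^{-1}\int|\widehat\chi(\xi)|^2|\xi|^{2+2H}\,d\xi.
\end{equation}
So (C) holds on every square that avoids the origin.

By scaling and stationarity of increments, $\P(\N_{m,n}(x))$ depends only on $n-m$, for all $x\in\R^2$ and all integers $m\le n$. It tends to zero as $n-m\to\infty$ by Proposition \ref{P:arm}. Hence, almost surely, there are arbitrarily small and arbitrarily large $r$ such that $|X|>r^H$ on the circle $\{|t|=r\}$. It follows that
\begin{equation}\label{compact}
\text{almost surely, every contour is compact and avoids the origin.}
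\end{equation}

For a planar continuum $\Gamma$, let $\beta_\Gamma(t,r)$ be the least $b$ such that $\Gamma\cap B(t,r)$ lies within distance $br$ of a line. Graczyk, Jones and Mihalache \cite[Theorem 1]{GJM} proved that if
\begin{equation}\label{wiggly}
\liminf_{r\to0}\frac1{\log(1/r)}\int_r^1\beta_\Gamma(t,s)^2\,\frac{ds}s\ge\beta_0^2\quad\text{for all }t\in\Gamma,
\end{equation}
then $\dimH\Gamma\ge1+c\beta_0^2$, with $c$ universal. We use this only in the next theorem. A similar strategy was applied to the Brownian frontier in \cite{BJPP}.

\begin{theorem}\label{T:all}
For each $H\in(0,1)$ there is $c_H>0$ such that for every $z\in\R$, almost surely, every continuum $\Gamma\subset X^{-1}(z)$ satisfies
\[ 1+c_H\le\dimH\Gamma\le\dimB\Gamma\le2-H-c_H. \]
The lower bound holds for all levels simultaneously.
\end{theorem}

\begin{proof}
The upper bound follows from Lemma \ref{L:cover} and \eqref{compact}, since \eqref{arm} holds with the same $\alpha$ at every point.

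For the lower bound, fix an integer $J\ge4/H$, a small $b>0$, and a $b$-net of the unit circle with at most $7/b$ points. Call the scale $k$ \emph{straight} at $x$ if, for some $w$ in the net,
\[ \Big|X\Big(x+\frac{i}{2J}e^{-k}w\Big)-X(x)\Big|\le b^{H/2}e^{-Hk}\quad\text{for all integers } J<i\le2J. \]
Fix $q$ scales and a direction for each. Apply (A2) to $X(x+\cdot)-X(x)$ at the corresponding points, in order of increasing distance from $x$, and then sum over the directions. This shows that the $q$ scales are all straight with probability at most $(C_Jb^{HJ/2-1})^q\le(C_Jb)^q$. So for small $b$, with probability at least $1-e^{-3n}$, at most $n/4$ of the scales $2\le k\le n$ are straight at $x$.

Let $\omega_k(x)$ be the supremum of $|X(s)-X(s')|$ over $s,s'\in B(x,2e^{-k})$ with $|s-s'|\le5be^{-k}$. By Lemma \ref{L:osc}, $\sum_{k=2}^ne^{Hk}\omega_k(x)\le Cb^{3H/4}n$ with probability at least $1-e^{-3n}$. For small $b$, at most $n/4$ of these scales then have $2\omega_k(x)>b^{H/2}e^{-Hk}$. By the Borel--Cantelli lemma, both counting bounds hold for all large $n$ at all points of an $e^{-n}$-net of any given square.

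Let $X$ be constant on a continuum $\Gamma$, let $t\in\Gamma$, and let $x$ be a net point within $e^{-n}$ of $t$. Suppose that $r=e^{-k}$ satisfies $e^{-n}\le br$, $2r<\operatorname{diam}\Gamma$ and $\beta_\Gamma(t,r)<b$. The component of $t$ in $\Gamma\cap B(t,r)$ reaches the boundary of the disc and stays within $2br$ of a line through $t$. So every point of some radius of the disc is within $3br$ of $\Gamma\cap B(t,r)$. For some $w$ in the net, every point of the segment $[x,x+rw]$ is then within $5br$ of this set. Hence either $k$ is straight at $x$, or $2\omega_k(x)>b^{H/2}e^{-Hk}$.

We conclude that $\beta_\Gamma(t,e^{-k})\ge b$ for at least $n/2-O(1)$ of the scales $k\le n$. This gives \eqref{wiggly} with $\beta_0=b/4$.
\end{proof}

\section{The slope process and the upper bound}\label{S:up}

In Sections \ref{S:up}--\ref{S:main} we write
\[ \eps=1-H,\qquad \ell=\log(1/\eps),\qquad a=e^{-\eps}. \]
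We assume that $\eps\le1/4$ is sufficiently small. \emph{In these sections the constants $c$ and $C$ do not depend on $H$.}

Fix a smooth radial function $\psi\ge0$, not identically zero, supported in $B(0,1/2)$. Let $Y$ be the stationary centered Gaussian field with covariance
\[ \E[Y(x)Y(0)]=\kappa\int_0^1e^{-2Hs}(\psi*\psi)(e^sx)\,ds, \]
where $\kappa\in[c,C]$ is chosen so that $\nabla Y(0)$ is a standard normal vector. The field $Y$ is smooth and isotropic. Its restrictions to sets at distance at least $1$ are independent. The value $Y(x)$ is independent of $\nabla Y(x)$ and has variance at least $c$. With the notation $\|Y\|(x)=|Y(x)|+|\nabla Y(x)|+\|\nabla^2Y(x)\|$, we have
\begin{equation}\label{tail}
\P\Big\{\sup_{B(0,1)}\|Y\|>u\Big\}\le Ce^{-cu^2}.
\end{equation}

Let $Y_j$, $j\in\Z$, be independent copies of $Y$, which we call \emph{layers}. The series
\begin{equation}\label{series}
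X(x)=\sum_{j\in\Z}e^{-Hj}\big[Y_j(e^jx)-Y_j(0)\big]
\end{equation}
converges locally uniformly almost surely. It has stationary increments and spectral density
\[ \frac{\kappa}{(2\pi)^2}\int_\R e^{-(2+2H)s}\,\widehat\psi(e^{-s}\xi)^2\,ds=b_H|\xi|^{-2-2H},\qquad c\le b_H\le C. \]
So it is a fractional Brownian surface. A change of normalization only relabels the levels, and we work with \eqref{series} from now on.

Define
\[ \xi_j(x)=(\nabla Y_j)(e^jx),\qquad g_k(x)=\sum_{j\le k}a^{k-j}\xi_j(x),\qquad Z_j(x)=\sup_{y\in\R^2}\frac{\|Y_j\|(e^jx+y)}{(1+|y|)^{1/4}}. \]
By \eqref{tail} and a union bound, $\P\{Z_j(x)>u\}\le Ce^{-cu^2}$. For fixed $x$, the \emph{slope process} $g_k=ag_{k-1}+\xi_k$ is a stationary reversible Gaussian Markov chain. Its invariant law $\pi$ is centered, with covariance $(1-a^2)^{-1}I$. The next lemma explains the name.

\begin{lemma}\label{L:taylor}
Suppose that $\|Y_j\|(e^jx+y)\le Z(1+|y|)^{1/4}$ for $|y|\le e^{j-k}$. Then for $|w|\le1$,
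\[ \Big|e^{H(k-j)}\big[Y_j(e^jx+e^{j-k}w)-Y_j(e^jx)\big]-{\bf 1}_{\{j\le k\}}a^{k-j}\xi_j(x)\cdot w\Big|\le3e^{-|j-k|/2}Z. \]
\end{lemma}

\begin{proof}
For $j\le k$, Taylor's formula gives the bound $e^{-(2-H)(k-j)}Z$. For $j>k$, bounding the two values of $Y_j$ separately gives $3e^{-(H-1/4)(j-k)}Z$.
\end{proof}

We now estimate the cost for the slope to avoid the unit disc. Fix $x$, and set $I_k={\bf 1}\{|g_k|\le1\}$ for $1\le k\le n$ and $I_k=0$ otherwise. Let $S=\sum_kI_k$.

\begin{lemma}\label{L:spec}
For $0<\eta\le1$ and $n\ge1$,
\[ \E e^{-\eta S}\le\exp\Big(-\frac{2\eps(n-1)}{\ell+C/\eta}\Big). \]
\end{lemma}

\begin{proof}
Let $P$ be the transition operator on $L^2(\pi)$. It is self-adjoint and nonnegative, and has norm $a$ on functions of mean zero. Let $V$ be the indicator of the unit disc, $p=\pi(V)\ge c\eps$ and $u=V/p-1$. For $k\ge1$ and $b=a^k$, the density of $(g_0,g_k)$ with respect to $\pi\otimes\pi$ is
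\[ \frac1{1-b^2}\exp\Big((1-a^2)\frac{2b\,y\cdot y'-b^2(|y|^2+|y'|^2)}{2(1-b^2)}\Big). \]
This is at most $e^{2\eps b}/(1-b^2)$ when $|y|,|y'|\le1$. Hence $\langle u,P^ku\rangle\le b^2/(1-b^2)+Cb$, and
\[ \mathsf G:=\sum_{k\ge0}\langle u,P^ku\rangle\le\frac1p+\sum_{k\ge1}\frac1{e^{2\eps k}-1}+\frac C\eps\le\frac{\ell+C}{2\eps}. \]

Let $\mathcal D(f)=\langle f,(1-P)f\rangle$ and $\mathcal Q(f)=\langle f,(e^{\eta V}-P)f\rangle$, so that $\mathcal Q(f)\ge\mathcal D(f)+\eta\langle f,Vf\rangle$. We have $\pi(f)=\langle f,V\rangle/p-\langle f,u\rangle$. The Cauchy--Schwarz inequality gives
\[ \pi(f)^2\le\Big(\sqrt{\langle f,Vf\rangle/p}+\sqrt{\mathsf G\,\mathcal D(f)}\Big)^2\le\Big(\frac1{\eta p}+\mathsf G\Big)\mathcal Q(f). \]
Also $\mathrm{Var}_\pi(f)\le\mathcal D(f)/(1-a)$. Therefore $\langle f,Pf\rangle\le\|f\|^2\le\Lambda\mathcal Q(f)$ with $\Lambda=(\ell+C/\eta)/(2\eps)$. The operator $P_\eta=e^{-\eta V/2}Pe^{-\eta V/2}$ thus has norm
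\[ \sup_f\frac{\langle f,Pf\rangle}{\langle f,Pf\rangle+\mathcal Q(f)}\le\frac\Lambda{\Lambda+1}\le e^{-1/(\Lambda+1)}. \]
Finally, $\E e^{-\eta S}=\langle e^{-\eta V/2},P_\eta^{n-1}e^{-\eta V/2}\rangle\le\|P_\eta\|^{n-1}$.
\end{proof}

Take $\theta=e^{-H}$ in the definition of $\N_{m,n}(x)$, so that $\Sigma_k(x)$ is the circle of radius $e^{-k}$ about $x$.

\begin{proposition}\label{P:up}
We have $\P(\N_{1,n}(x))\le Ce^{-\lambda_-n}$, where $\lambda_-=\frac{2\eps}\ell(1-C\ell^{-1/2})$. Consequently, for every $z$, almost surely every contour $\Gamma$ at level $z$ has $\dimB\Gamma\le2-H-\lambda_-$.
\end{proposition}

\begin{proof}
For $|w|=1$, let $W_k(w)=e^{Hk}(X(x+e^{-k}w)-X(x))$. Let $A_k$ and $O_k$ be the mean and the oscillation of $W_k$ on the unit circle. The proof has three steps.

(1). \emph{Each scale of bounded oscillation has a fixed cost.} By isotropy, $\E[A_jW_k(w)]$ does not depend on $w$. So the sequence $(A_k)$ is independent of the family $(W_k-A_k)$, and hence of $(O_k)$.

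We claim that $\mathrm{Var}(A_k\,|\,A_j,\,j\ne k)\ge c$. It suffices to take $k=0$ and $x=0$. Let $\chi$ be a smooth function that equals $1$ on the unit circle and is supported in $\{1/2<|y|<2\}$. Any finite combination $A_0-\sum_{j\ne0}c_jA_j$ is a linear functional of $X$ whose value at $\chi$ is $1$. Its variance is therefore at least $\|\chi\|_{\mathrm{CM}}^{-2}$, and the claim follows from \eqref{CM}.

On $\N_{1,n}(x)$ we have $|A_k|\le O_k+1$ for $1\le k\le n$. Condition on $(O_k)$ and reveal the $A_k$ one at a time. For each $K_0$ we obtain $q=q(K_0)<1$, independent of $H$, such that
\begin{equation}\label{block}
\P(\N_{1,n}(x))\le\E q^{S'},\qquad S'=\#\{1\le k\le n:O_k\le K_0\}.
\end{equation}

(2). \emph{The oscillation is bounded at most scales of small slope.} We show that for some $c_0>0$ and $C_0\ge1$,
\begin{equation}\label{Xi}
\E e^{\Xi}\le1,\quad\text{where}\quad\Xi=c_0\sum_kI_kO_k-C_0S.
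\end{equation}
By Lemma \ref{L:taylor}, $O_k\le2|g_k|+6\sum_je^{-|j-k|/2}Z_j$. Write $Y_j(e^jx+y)=\xi_j\cdot\E[Y(y)\nabla Y(0)]+Y_j'(y)$, where $Y_j'$ is independent of $\xi_j$. This gives $Z_j\le C|\xi_j|+Z_j'$, where the $Z_j'$ are i.i.d., have uniformly Gaussian tails, and are independent of the slope process.

The backward innovation $\tilde\xi_j=g_{j-1}-ag_j$ is standard normal and independent of $(g_i)_{i\ge j}$. If $I_k=1$ and $j\le k$, then
\[ |\xi_j|\le|g_j|+|g_{j-1}|\le2+2\sum_{i=j}^k|\tilde\xi_i|. \]
It follows that $\sum_kI_kO_k\le C(S+T_1+T_2+T_3)$, where
\begin{gather*}
T_1=\sum_j|\xi_j|\sum_{k<j}I_ke^{-(j-k)/2},\qquad T_2=\sum_j|\tilde\xi_j|\sum_{k\ge j}I_ke^{-(k-j)/2},\\
T_3=\sum_jZ_j'\sum_kI_ke^{-|j-k|/2}.
\end{gather*}
In each $T_i$ the inner sums are at most $5$, and their total over $j$ is at most $5S$. Apply Lemma \ref{L:pred} forward in time for $T_1$, backward in time for $T_2$, and conditionally on the slope process for $T_3$. We get $\E e^{T_i-CS}\le1$ for each $i$, and H\"older's inequality gives \eqref{Xi}.

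(3). Take $K_0=2C_0/c_0$. Then
\[ S'\ge S-\frac1{K_0}\sum_kI_kO_k=\frac S2-\frac{\Xi}{2C_0}. \]
Let $\eta=\ell^{-1/2}$. For small $\eps$ we have $q\le e^{-2C_0\eta}$. By \eqref{block}, H\"older's inequality and \eqref{Xi},
\[ \P(\N_{1,n}(x))\le\E\big[e^{-C_0\eta S}e^{\eta\Xi}\big]\le\big(\E e^{-\eta S}\big)^{1-\eta}. \]
Lemma \ref{L:spec} now gives the first assertion. By scaling, \eqref{arm} holds with $\alpha=\lambda_-/H$. The second assertion follows from Lemma \ref{L:cover} and \eqref{compact}.
\end{proof}

\section{Construction of gates}\label{S:gates}

We use the parameters
\[ K=\ell^3,\qquad R=\ell^4,\qquad D=\eps^{-6},\qquad\tau=\ell^{-2}, \]
and the function $h(g)=\big((|g|/R)^\tau-1\big)_+$ on $\R^2$. The following lemma is the counterpart of Lemma \ref{L:spec}.

\begin{lemma}\label{L:sub}
Let $\lambda_+=\frac{2\eps}\ell(1+C\ell^{-1}\log\ell)$, with $C$ large enough. Let $\xi$ be a standard normal vector in $\R^2$, and let $E$ be any event with $\P(E^c)\le\eps^{12}$. Then
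\[ \E[h(ag+\xi);E]\ge e^{-\lambda_+}h(g)\quad\text{for }R<|g|\le\eps^{-2}. \]
\end{lemma}

\begin{proof}
Put $\varphi=(|g|/R)^\tau\in(1,e^{2/\ell}]$ and $u=\log(|ag+\xi|/|ag|)$. Since $\log|\cdot|$ is subharmonic in the plane, $\E u\ge0$. Moreover $u\ge1/(2|g|)$ when $\xi\cdot g\ge|g|$. The inequality $e^s\ge1+s+s_+^2/2$ gives $\E e^{\tau u}\ge1+c\tau^2|g|^{-2}$.

Now $h(ag+\xi)\ge\varphi a^\tau e^{\tau u}-1$. By the Cauchy--Schwarz inequality, $\E[h(ag+\xi);E^c]\le C\eps^6$, which is negligible compared with $\tau^2|g|^{-2}\ge\eps^4\ell^{-4}$. Hence
\[ \E[h(ag+\xi);E]\ge h(g)+\varphi\,\big(c\tau^2|g|^{-2}-\eps\tau\big). \]
If $|g|^2\le c\tau/\eps$, the right side is at least $h(g)$. Otherwise $h(g)\ge\tau\log(|g|/R)\ge\tau(\ell/2-6\log\ell)$, and the right side is at least
\[ \Big(1-\frac{\eps e^{2/\ell}}{\ell/2-6\log\ell}\Big)h(g)\ge e^{-\lambda_+}h(g).\qedhere \]
\end{proof}

In the rest of this section we study
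\[ U=f+F,\qquad F(x)=\sum_{j\ge1}e^{-Hj}Y_j(e^jx), \]
where $f$ is a deterministic $C^1$ function that stands for the coarse layers. Fix a vector $v$ with $2R\le|v|\le\eps^{-2}$. By isotropy we may use coordinates in which $v=(0,|v|)$. Define
\[ G_0(x)=v,\qquad G_j(x)=aG_{j-1}(x)+\xi_j(x),\qquad Z_j^*(x)=\sup_{|y|\le j^2}\frac{\|Y_j\|(e^jx+y)}{(1+|y|)^{1/4}}. \]
Let $\mathcal C_n$ be the closed set of points $x$ such that $|G_j(x)|\ge R$ and $Z_j^*(x)\le K$ for $1\le j\le n$. A \emph{gate} is a point of $\bigcap_n\mathcal C_n$ at which $U$ vanishes.

\begin{lemma}\label{L:square}
Let $\mathsf S$ be a closed axis-parallel square of side $2$. Suppose that $f$ vanishes at the center of $\mathsf S$ and that $|\nabla f-v|\le K$ on $\mathsf S$. With probability at least $\eps^5$, the gates in $\mathsf S$ have Hausdorff dimension at least $2-H-\lambda_+$.
\end{lemma}

\begin{proof}
Let $h_j(g)=\E[h(ag+\xi_j(0));Z_j^*(0)\le K]$ and
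\[ M_n(x)=\prod_{j=1}^n\frac{h(G_j(x))\,{\bf 1}\{Z_j^*(x)\le K\}}{h_j(G_{j-1}(x))}, \]
where a factor with zero denominator is read as $1$. The $j$-th factor depends only on $G_{j-1}(x)$ and on the restriction of $Y_j$ to $B(e^jx,j^2)$. It has mean $1$ given the earlier layers.

Lemma \ref{L:sub} applies to $h_j$, because $\P\{Z_j^*(0)>K\}\le Ce^{-cK^2}$. Note also that $|\xi_j|\le Z_j^*$ and $a\eps^{-2}+K\le\eps^{-2}$. By induction, $M_n(x)>0$ implies that $x\in\mathcal C_n$ and $R<|G_j(x)|\le\eps^{-2}$ for $j\le n$. In that case the product telescopes to give
\begin{equation}\label{Mbound}
M_n(x)\le e^{\lambda_+n}\,h(G_n(x))/h(v)\le C\ell e^{\lambda_+n}.
\end{equation}
Let $\phi_n=\frac n2{\bf 1}_{[-1/n,1/n]}$, and define a random measure on $\mathsf S$ by
\[ \nu_n(dx)=M_n(x)\,\phi_n(U(x))\,dx. \]

\emph{First moment.} On each vertical segment across $\mathsf S$, the function $f$ increases at a rate between $|v|/2$ and $2|v|$, and $|f|\le K$ at the midpoint. Hence $\int_{\mathsf S}\phi_n(f(x)+s)\,dx\ge1/|v|\ge\eps^2$ for $|s|\le K+1$. If $M_n(0)>0$, the sum of the first $n$ terms of $F(0)$ is at most $K$ in absolute value. The rest of the series is independent of $M_n(0)$ and tends to zero in probability. By stationarity, for large $n$,
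\begin{equation}\label{first}
\E\nu_n(\mathsf S)=\E\Big[M_n(0)\int_{\mathsf S}\phi_n(f(x)+F(0))\,dx\Big]\ge\eps^2/2.
\end{equation}

\emph{Second moment.} For distinct $x,y\in\mathsf S$, let $m\ge1$ be the least integer such that $e^j|x-y|>2j^2+1$ for all $j\ge m$. Then $e^m\le C|x-y|^{-1}\log^2(9/|x-y|)$. By \eqref{Mbound}, $M_n(x)\le C\ell e^{\lambda_+m}M'$, where $M'$ is the product of the factors of $M_n(x)$ with $j>m$.

The variable $Y_m(e^mx)$ is independent of the collection formed by $\xi_m(x)$, the restriction of $Y_m$ to $B(e^my,m^2)$, and all other layers. This collection determines $M'$, $M_n(y)$, $U(y)$ and $U(x)-e^{-Hm}Y_m(e^mx)$. So integrating out $Y_m(e^mx)$ replaces $\phi_n(U(x))$ by at most $Ce^{Hm}$.

Next, condition on the layers $j\le m$ and on the restrictions of $Y_j$ to $B(e^jy,j^2)$ for $j>m$. These determine $M_n(y)$ and $U(y)$. By the choice of $m$, the conditional mean of $M'$ is $1$.

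Finally, $\E[M_n(y)\phi_n(U(y))]\le C\ell$. To see this, bound the first factor of $M_n(y)$ by \eqref{Mbound} and integrate out $Y_1(ey)$. Altogether,
\[ \E\big[M_n(x)\phi_n(U(x))M_n(y)\phi_n(U(y))\big]\le C\ell^2e^{(H+\lambda_+)m}. \]
Since $H+\lambda_+\le1$, this gives $\E[\nu_n(\mathsf S)^2]\le C\ell^2$. For $0<\gamma<2-H-\lambda_+$ it also gives
\[ \sup_n\E\iint|x-y|^{-\gamma}\,\nu_n(dx)\,\nu_n(dy)<\infty. \]

\emph{Conclusion.} By \eqref{first} and the Paley--Zygmund inequality, $\nu_n(\mathsf S)\ge\eps^2/4$ with probability at least $c\eps^4\ell^{-2}\ge2\eps^5$. By Markov's inequality and Fatou's lemma, with probability at least $\eps^5$ there is a subsequence along which $\nu_n(\mathsf S)\ge\eps^2/4$ and the $\gamma$-energies are bounded. Any weak limit point of this subsequence is a nonzero measure of finite $\gamma$-energy. It is carried by the gates, because $\nu_n$ is carried by $\mathcal C_n\cap\{|U|\le1/n\}$, and these closed sets decrease with $n$. The gates then have dimension at least $\gamma$. Let $\gamma\uparrow2-H-\lambda_+$.
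\end{proof}

We now use many squares at once and attach paths to the gates. Call $f$ \emph{steep} if, with $v=\nabla f(0)$,
\[ 2R\le|v|\le\eps^{-2},\qquad|f(0)|\le K,\qquad\sup_{B(0,6D)}|\nabla f-v|\le K. \]
Let $\A=\{y:D\le|y|\le6D\}$. Call a continuous function $U$ \emph{gated} if there are compact sets $\mathcal Z^-,\mathcal Z^+\subset\A\cap\{U=0\}$ with the following properties.
\begin{enumerate}
\item[(i)] $\dimH\mathcal Z^\pm\ge2-H-\lambda_+$.
\item[(ii)] Any $x^-\in\mathcal Z^-$ and $x^+\in\mathcal Z^+$ are joined by two paths in $\A$ that together wind once around the origin. Except at the endpoints, $U>0$ on one path and $U<0$ on the other.
\end{enumerate}

\begin{proposition}\label{P:gated}
For each steep $f$ there is an event $\Omega(f)$, of probability at least $1-\eps$, on which $f+F$ is gated. Its indicator is a measurable function of $f$ and of the restrictions to $\A$ of $Y_j(e^j\,\cdot)$, $j\ge1$.
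\end{proposition}

\begin{proof}
We have $|f(y)-|v|y_2|\le7KD$ on $B(0,6D)$. So for each integer $i$ with $3D\le5|i|\le4D$, the function $f$ has exactly one zero on $\{5i\}\times[-D,D]$. Let $\mathsf S_i$ be the square of side $2$ centered at this zero. Let $\mathcal Z^\pm$ be the set of gates in the squares with $\pm i>0$. Define $\Omega(f)$ to be the event that (i) holds and
\begin{equation}\label{tame}
\|Y_j\|(e^jy)\le K\sqrt j\quad\text{for all }y\in\A,\ j\ge1.
\end{equation}

The gates in $\mathsf S_i$ depend only on the fields $Y_j(e^j\,\cdot)$ within distance $j^2e^{-j}<1$ of $\mathsf S_i$. Hence $\Omega(f)$ has the stated dependence, and the sets of gates in different squares are independent. By Lemma \ref{L:square} and \eqref{tail},
\[ \P(\Omega(f)^c)\le2(1-\eps^5)^{D/6}+\sum_{j\ge1}CD^2e^{2j}e^{-cK^2j}\le\eps. \]

It remains to prove (ii) on $\Omega(f)$. Let $x\in\mathcal Z^\pm$. The bound $Z_j^*(x)\le K$ and \eqref{tame} together give $\|Y_j\|(e^jx+y)\le K(1+|y|)^{1/4}$ for all $|y|\le e^j$. Since $U(x)=0$ and $f$ is steep, Lemma \ref{L:taylor} yields
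\begin{equation}\label{flat}
\big|e^{Hk}U(x+e^{-k}w)-G_k(x)\cdot w\big|\le CK\quad\text{for }k\ge0,\ |w|\le1.
\end{equation}
Let $n_k=G_k(x)/|G_k(x)|$. Since $|G_k|\ge R$ and $|G_{k+1}-aG_k|\le K$, we have $n_k\cdot n_{k+1}\ge0.9$. So every $w$ on the segment from $n_k$ to $e^{-1}n_{k+1}$ satisfies $G_k(x)\cdot w\ge R/4>CK$.

By \eqref{flat}, $U$ is positive on the infinite polygonal path with vertices $x+e^{-k}n_k$, $k\ge0$, which converges to $x$. It is negative on the polygonal path with vertices $x-e^{-k}n_k$. Here $n_0=(0,1)$. Extend the two paths vertically to the heights $2D$ and $-2D$. The signs persist, because $|F|\le CK$ on $\A$ by \eqref{tame}, and hence
\[ \pm U(x\pm sn_0)\ge s(|v|-K)-CK>0\quad\text{for } s\ge1 \]
along the extensions. On the segments $[-5D,5D]\times\{\pm2D\}$ we have $\pm U\ge2D|v|-7KD-CK>0$.

Given $x^-$ and $x^+$, join their upper paths along the upper segment and their lower paths along the lower segment. The resulting closed curve lies in $\A$. It differs from the boundary of a rectangle around the origin only within distance $1$ of $x^\pm$. This proves (ii).
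\end{proof}

\section{Dimension and topology of the contours}\label{S:main}

Fix $z\in\R$, and let $U_{x,k}(y)=e^{Hk}\big(X(x+e^{-k}y)-z\big)$. The next proposition shows that gated annuli are too frequent for any contour to avoid them.

\begin{proposition}\label{P:every}
Almost surely there is a set $E_z$ of zero one-dimensional Hausdorff measure with the following property. For each $t\in X^{-1}(z)\setminus E_z$ there are arbitrarily large $k$ and points $x\in B(t,e^{-k})$ such that $U_{x,k}$ is gated.
\end{proposition}

\begin{proof}
It suffices to consider $t$ in a closed square $T$ that avoids the origin. Fix $k_0\ge1$ with $8De^{-k_0}<\operatorname{dist}(0,T)$. Let $\Lambda_n$ be an $e^{-n}$-net of $T$ with $O(e^{2n})$ points. Write $U_{x,k}=f_{x,k}+F_{x,k}$, where
\[ F_{x,k}(y)=\sum_{j\ge1}e^{-Hj}Y_{k+j}(e^{k+j}x+e^jy). \]
The function $f_{x,k}$ is determined by the layers $j\le k$ and the values $Y_j(0)$, $j>k$. It satisfies $\nabla f_{x,k}(y)=g_k(x+e^{-k}y)$. For $x\in\Lambda_n$, we bound the numbers of scales $1\le k\le n$ of three bad kinds.

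(1). \emph{Failed scales.} Say that $k\ge k_0$ fails if $f_{x,k}$ is steep and the event $\Omega(f_{x,k})$, formed with the layers of $F_{x,k}$, does not occur. Condition on the layers $j\le k$, and on the fields $Y_j(e^j\,\cdot)$, $j>k$, outside $B(x,7De^{-k})$. This information determines $f_{x,k}$. Since $e^2>7$, it also determines which scales $k'\le k-2$ fail. It is independent of the fields $Y_j(e^j\,\cdot)$, $j>k$, on $B(x,6De^{-k})$.

By Proposition \ref{P:gated}, the conditional probability that $k$ fails is at most $\eps$. If $n/10$ scales fail, then $n/20$ scales of the same parity fail. This has probability at most $2^n\eps^{n/20}\le e^{-3n}$.

(2). \emph{Rough scales.} Let $\widehat Z_j=\sup_{|y|\le6D}\|Y_j\|(e^jx+y)$ and $\mathcal R_k=\sum_jw_{k-j}\widehat Z_j$, where
\[ w_i=\eps a^i+\min\{2,6De^{-i}\}\quad(i\ge0),\qquad w_i=e^{i/2}\quad(i<0). \]
From the definitions,
\begin{equation}\label{rough}
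\max\Big\{\eps|g_k(x)|,\ |F_{x,k}(0)|,\ \sup_{B(0,6D)}|\nabla f_{x,k}-g_k(x)|\Big\}\le\mathcal R_k.
\end{equation}
Call $k$ rough if $\mathcal R_k>K/2$. We have $W=\sum_iw_i\le C\ell$, and $W^{-1}\sum_{k=1}^n\mathcal R_k=\sum_jp_j\widehat Z_j$ with $0\le p_j\le1$ and $\sum_jp_j=n$. By \eqref{tail}, $\E e^{\widehat Z_j}\le CD^2$. Independence and Jensen's inequality give $\E\exp\sum_jp_j\widehat Z_j\le(CD^2)^n$.

So, outside an event of probability $e^{-3n}$, we have $\sum_{k=1}^n\mathcal R_k\le C\ell^2n$. As $K=\ell^3$, fewer than $n/10$ scales are then rough.

(3). \emph{Scales of small slope.} Call $x\in\Lambda_n$ slow if $|g_k(x)|<2R$ for at least $n/2$ scales. Let $q=\lceil4e^4R^2\rceil$, so that $q\eps\to0$ as $\eps\to0$. Given $(g_i)_{i\le k-q}$, the vector $g_k$ is Gaussian with covariance at least $(q/2)I$. So $|g_k|<2R$ has conditional probability at most $4R^2/q\le e^{-4}$. If $x$ is slow, some residue class modulo $q$ contains at least $n/(2q)$ such scales. Hence
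\[ \P\{x\text{ is slow}\}\le q\,2^{n/q+1}e^{-2n/q}\le2qe^{-n/q}\le2qe^{-3\eps n}. \]

The variable $Y_{k_0}(e^{k_0}x)$ is independent of the slope process at $x$ together with the rest of the series for $X(x)$. So $X(x)$ has a bounded conditional density given the slope process. Let $\Lambda_n'$ be the set of slow $x\in\Lambda_n$ with $|X(x)-z|\le ne^{-Hn}$. Then, as $n\to\infty$,
\[ \E\,\#\Lambda_n'=O\big(ne^{(2-H-3\eps)n}\big)=O\big(ne^{(1-2\eps)n}\big). \]
Therefore $E_z=\limsup_n\bigcup_{x\in\Lambda_n'}B(x,e^{-n})$ has zero one-dimensional Hausdorff measure almost surely.

(4). By the Borel--Cantelli lemma, for all large $n$ every $x\in\Lambda_n$ has fewer than $n/5$ failed or rough scales. Let $t\in T\cap X^{-1}(z)\setminus E_z$. Take $n$ large and $x\in\Lambda_n$ within $e^{-n}$ of $t$. By \eqref{modulus}, $|X(x)-z|\le ne^{-Hn}$, so $x$ is not slow.

There is therefore a scale $k\in[\sqrt n,n-\sqrt n]$ with $|g_k(x)|\ge2R$ that is neither failed nor rough. For this scale $|U_{x,k}(0)|\le1$, and \eqref{rough} shows that $f_{x,k}$ is steep. Since $k$ does not fail, $U_{x,k}$ is gated.
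\end{proof}

To identify the shape of the contours we need three classical facts from topology. A \emph{triod} is a homeomorphic image of the letter Y.
\begin{itemize}
\item[(T1)] In a continuum $\Gamma$, the set of points without arbitrarily small connected neighborhoods is either empty or contains a continuum. If it is empty, $\Gamma$ is locally connected. A locally connected continuum that contains no triod is an arc or a Jordan curve. See \cite[Chapters V and VIII]{Na}.
\item[(T2)] Every family of disjoint triods in the plane is countable \cite{Mr}.
\item[(T3)] If a closed subset of the plane separates two points, then so does one of its components. An arc does not separate the plane. See \cite[Chapter V]{Ne}.
\end{itemize}

\begin{theorem}\label{T:main}
There are $H_0<1$ and $C<\infty$ with the following property. Let $X$ be the fractional Brownian surface of index $H\in(H_0,1)$, and let $z\in\R$. Then almost surely:
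\begin{enumerate}
\item[(i)] every continuum $\Gamma\subset X^{-1}(z)$ satisfies \eqref{main};
\item[(ii)] $X^{-1}(z)$ has contours, and each of them is a Jordan curve.
\end{enumerate}
\end{theorem}

\begin{proof}
(i). The upper bound is Proposition \ref{P:up}. A continuum has positive one-dimensional Hausdorff measure, so $\Gamma$ contains a point $t\notin E_z$. Choose $x$ and $k$ as in Proposition \ref{P:every}, with $12De^{-k}<\operatorname{diam}\Gamma$, and use the coordinates of $U_{x,k}$.

The set $\Gamma$ meets both components of the complement of $\A$. It therefore meets every closed curve in $\A$ that winds once around the origin. For $x^-\in\mathcal Z^-$ and $x^+\in\mathcal Z^+$, there is such a curve that meets the level set only at $x^-$ and $x^+$. So $\Gamma$ contains $x^-$ or $x^+$. This holds for every pair, so $\Gamma$ contains all of $\mathcal Z^-$ or all of $\mathcal Z^+$. Hence $\dimH\Gamma\ge2-H-\lambda_+$.

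(ii). The function $X-z$ takes both signs almost surely, so contours exist by (T3). Let $\Gamma$ be one of them. It is a continuum by \eqref{compact}.

Let $t\in\Gamma\setminus E_z$. The closed curves above provide arbitrarily small open neighborhoods $V$ of $t$ whose boundaries meet $\Gamma$ in at most two points. Since $\Gamma$ is a continuum, every component of $\Gamma\cap\overline V$ meets $\partial V$. There are thus at most two components, and the one containing $t$ is a connected neighborhood of $t$ in $\Gamma$. The set $E_z$ contains no continuum, so $\Gamma$ is locally connected by (T1).

By (T2), only countably many level sets of a continuous function contain a triod. Let $T$ be a square that avoids the origin. The set of functions in $C(T)$ that vanish on some triod is analytic, hence universally measurable. By Fubini's theorem, for almost every $z$ the set $X^{-1}(z)\cap T$ almost surely contains no triod. By (C) this holds for every $z$. Using countably many squares, \eqref{compact} and (T1), we see that $\Gamma$ is an arc or a Jordan curve.

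By the proof of (i), $\Gamma$ contains a gate. So there is a path from a point of $\{X>z\}$ to a point of $\{X<z\}$ that meets $X^{-1}(z)$ at a single point, which lies in $\Gamma$. By (T3), some component of $X^{-1}(z)$ separates the endpoints of this path. That component meets the path, so it is $\Gamma$. Thus $\Gamma$ separates the plane and is not an arc.
\end{proof}

\begin{corollary}\label{C:KH}
For every $H$ sufficiently close to $1$ and every $z$, almost surely every contour $\Gamma$ at level $z$ satisfies
\[ \dimH\Gamma>\frac{3-H}2>\frac{10-3H}7. \]
Hence the Kondev--Henley and Isichenko--Kalda formulas both fail, for Hausdorff dimension and for box dimension.
\end{corollary}

\begin{proof}
For small $\eps$, the lower bound in \eqref{main} is at least $1+\eps-3\eps/\ell$. The two predicted values are $1+\eps/2$ and $1+3\eps/7$.
\end{proof}

\begin{remark}
\textup{The expression $2-H-2\eps/\ell$ exceeds \eqref{KH} only when $\eps<e^{-4}\approx0.018$. The theorem is therefore compatible with \eqref{KH} being a good numerical approximation at moderate $H$. We have not estimated $H_0$. We also do not prove that all contours have exactly the same dimension, and the exact value for a given $H$ remains open.}
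\end{remark}

\section{Applications to stochastic heat equations}\label{S:SHE}

Let $u=(u_1,\dots,u_d)$ solve
\[ \partial_tu_j=\Delta u_j+\dot W_j\quad\text{on }(0,\infty)\times\R^N,\qquad u_j(0,\cdot)=0. \]
The $\dot W_j$ are independent Gaussian noises, white in time, with spatial covariance $|x-y|^{-\beta}$, where $0<\beta<2\wedge N$. Space-time white noise is allowed when $N=1$, and then $\beta=1$. Put
\[ H=1-\frac\beta2,\qquad\rho((t,x),(s,y))=|t-s|^{H/2}+|x-y|^H,\qquad Q=\frac{N+2}H. \]
For $d<Q$, Lee and Xiao \cite[Theorem 5.3]{LX} showed that $r^{Q-d}(\log\log(1/r))^{d/Q}$ is the exact Hausdorff measure function of the level sets in the metric $\rho$. The next theorem shows that all of this measure sits on one-point components.

\begin{theorem}\label{T:SHE}
Let $d<Q$, and let $T'$ be a compact interval in $(0,\infty)\times\R^N$. There is $\alpha>0$ such that for every $z\in\R^d$, almost surely, the points of $T'$ whose component in $u^{-1}(z)$ has more than one point form a set of $\rho$-Hausdorff dimension at most $Q-d-\alpha$.
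\end{theorem}

\begin{proof}
Choose a compact interval $T\subset(0,\infty)\times\R^N$ that contains $T'$ in its interior. By \cite[Section 5]{LX}, condition (A) holds on $T$, and the covariance of $u_1$ has the form required in Lemma \ref{L:B}, with
\[ e_{t,x}(\tau,\xi)=e^{-i\xi\cdot x}\big(e^{-i\tau t}-e^{-t|\xi|^2}\big),\qquad\mu(d\tau\,d\xi)=\frac{C|\xi|^{\beta-N}}{|\xi|^4+\tau^2}\,d\tau\,d\xi. \]
Take $\|(\tau,\xi)\|=|\tau|^{1/2}+|\xi|$. The bound on the increments of $e_{t,x}$ follows from the mean value theorem, and the formula for the tails of $\mu$ follows from parabolic scaling. So (B) holds.

Let $\chi\in C_c^\infty((0,\infty)\times\R^N)$ equal $1$ on $T$. The test function $(\partial_t-\Delta)\chi$ belongs to the Cameron--Martin space of $\dot W_1$, and adding it to the noise adds $\chi$ to $u_1$. So (C) holds, and Theorem \ref{T:gen} applies.
\end{proof}

In two space dimensions, the main theorem describes the contours of the solution at a fixed time.

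\begin{theorem}\label{T:slice}
Let $N=2$, $d=1$ and $0<\beta<2(1-H_0)$. Fix $t>0$ and $z\in\R$. Almost surely, every bounded component of $\{x:u(t,x)=z\}$ is a point or a Jordan curve, and every continuum in this set satisfies \eqref{main} with $H=1-\beta/2$. Its Hausdorff and box dimensions are thus
\[ 1+\frac\beta2-(1+o(1))\frac{\beta}{\log(1/\beta)}\qquad\text{as }\beta\to0. \]
\end{theorem}

\begin{proof}
The field $V=u(t,\cdot)$ is stationary, with spectral density $b|\xi|^{-2-2H}(1-e^{-2t|\xi|^2})$ for some $b>0$. Its Cameron--Martin space therefore contains $C_c^\infty(\R^2)$. Let $S$ be an independent Gaussian field with stationary increments, $S(0)=0$, and spectral density $b|\xi|^{-2-2H}e^{-2t|\xi|^2}$. Then $S$ is smooth, and $X=V-V(0)+S$ is a fractional Brownian surface.

Let $T$ be a square that avoids the origin, and let $\mathcal B\subset C(T)$ be a Borel set with $\P\{X|_T\in\mathcal B\}=0$. Shift $V$ by multiples of a test function that equals $1$ at the origin and vanishes on $T$. This shows that $\P\{(X-s)|_T\in\mathcal B\}=0$ for every $s\in\R$. Integrating in $s$ and changing variables, we get $\P\{(V+S-s)|_T\in\mathcal B\}=0$ for almost every $s$. Conditioning on $S$ and applying the Cameron--Martin theorem again gives $\P\{V|_T\in\mathcal B\}=0$.

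So the law of $V|_T$ is absolutely continuous with respect to that of $X|_T$. Theorem \ref{T:main} now gives the assertions for components and continua contained in the interior of $T$. Since $V$ is stationary, the same is true for every square, and we exhaust the plane by squares.
\end{proof}

\end{document}
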